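# Arithmeticity for Smooth Totally Non-Symplectic Actions of $\mathbb R^k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a locally free $C^\infty$ action of $\mathbb R^k$ on a compact manifold, with an ergodic absolutely continuous hyperbolic measure no two of whose Lyapunov exponents are negatively proportional. We show that it is measure theoretically isomorphic to the suspension of an affine action on a finite quotient of a nilmanifold, by an isomorphism that is smooth along stable manifolds. The rank $k\ge2$ is unrelated to the dimension, and the exponents may be multiple, positively proportional or resonant. This takes the arithmeticity theorems of Katok–Rodriguez Hertz and of Uzman beyond maximal rank. For $k+1$ distinct exponents in general position, with any multiplicities, class $C^{1+\theta}$ suffices.

## 1. Introduction

### 1.1. Statement of the Main Results

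Let $M$ be a compact manifold and $A=\mathbb R^k$, with $2\le k<\dim M$. A **system** $(\mu,\alpha)$ is an action $\alpha$ of $A$ on $M$ with an invariant Borel probability measure $\mu$. A locally free ergodic system has an Oseledets splitting
$$TM=O\oplus E,\qquad E=\bigoplus_{\chi\in\Sigma}E^\chi,\qquad m_\chi=\dim E^\chi,$$
where $O$ is tangent to the orbits and $\Sigma\subset A^*$ is the set of nonorbital Lyapunov exponents. The system is **hyperbolic** if $0\notin\Sigma$. It is **totally non-symplectic** (TNS) if moreover no element of $\Sigma$ is a negative multiple of another. An element $b\in A$ is **regular** if no $\chi\in\Sigma$ vanishes at it, and $W^s_b(x)$ denotes the stable manifold of $\alpha_b$ through $x$.

Let $N$ be a simply connected nilpotent Lie group, and let $\Gamma_0\le N\rtimes\operatorname{Aut}(N)$ contain a lattice of $N$ with finite index. We call $Y=\Gamma_0\backslash N$ an **infranil orbifold**. Its affine maps are those induced by affine maps of $N$ that normalize $\Gamma_0$. If a lattice $Z\le A$ acts on $Y$ by affine maps $\gamma_z$, the **suspension** of $\gamma$ is the quotient of $A\times Y$ by $(s+z,y)\sim(s,\gamma_zy)$. It carries normalized Haar measure, and $A$ acts by translating $s$.

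**Theorem 1.** *Let $(\mu,\alpha)$ be a $C^\infty$ system. If*

- *it is locally free and ergodic,*
- *$\mu$ is absolutely continuous, and*
- *it is hyperbolic and TNS,*

*then there are*

- *an infranil orbifold $Y=\Gamma_0\backslash N$ of dimension $\dim M-k$, and*
- *a lattice $Z\le\mathbb R^k$ and an affine action $\gamma$ of $Z$ on $Y$*

*such that $(\mu,\alpha)$ is measure theoretically isomorphic to the suspension of $\gamma$. Furthermore,*

- *the Lie algebra of $N$ has a grading $\bigoplus_{\chi\in\Sigma}V_\chi$, with $\dim V_\chi=m_\chi$, which the linear parts of $\Gamma_0$ and $\gamma$ preserve;*
- *the lift $\Psi:A\times N\to M$ of the isomorphism is smooth along stable manifolds. That is, let $b$ be regular and let $N_b\le N$ have Lie algebra $\bigoplus_{\chi(b)<0}V_\chi$. For almost every $(s,m)$, the map $n\mapsto\Psi(s,mn)$ agrees almost everywhere with a $C^\infty$ diffeomorphism $N_b\to W^s_b(\Psi(s,m))$.*

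**Theorem 2.** *Let $(\mu,\alpha)$ be a locally free ergodic $C^{1+\theta}$ system, $0<\theta\le1$, with $\mu$ absolutely continuous. Suppose that $\Sigma$ has exactly $k+1$ elements, any $k$ of which are linearly independent. The multiplicities are arbitrary. Then the conclusion of Theorem 1 holds with $N$ abelian and with $C^{1+\theta}$ in place of $C^\infty$.*

**Remark 1.** Uzman's theorem [U, Theorem 1] concerns $\dim M=2k+1$, with positive entropy for every nonzero element. Then there are $k+1$ simple exponents in general position [U, §4], and $\mu$ is absolutely continuous [KKR]. So his setting is the case $m_\chi\equiv1$ of Theorem 2. His constant time change is a linear map taking $\mathbb Z^k$ to $Z$, and we recover his Cartan model in Remark 3. We do not address the Whitney regularity of the isomorphism, which is also asserted in [U].

**Corollary 1.** *Let a $C^\infty$ action of $\mathbb Z^k$ on a compact manifold preserve an ergodic, absolutely continuous, hyperbolic TNS measure. Then it is isomorphic to the action induced from an affine action of a finite index subgroup on an infranil orbifold. The same holds for $C^{1+\theta}$ actions with exponents as in Theorem 2.*

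**Corollary 2.** *Let $(\mu,\alpha)$ be a locally free, ergodic, hyperbolic $C^\infty$ system with simple and pairwise non-proportional exponents. If the entropy function $t\mapsto h_\mu(\alpha_t)$ is non-differentiable along each Lyapunov hyperplane, then the conclusion of Theorem 1 holds.*

**Corollary 3.** *Under the hypotheses of either theorem, $e^{\chi(z)}$ is an algebraic unit for all $\chi\in\Sigma$ and $z\in Z$. The Jacobian of $\alpha_t$ along $E^\chi$ is measurably cohomologous to $e^{m_\chi\chi(t)}$.*

**Remark 2.** The TNS hypothesis cannot be dropped. Take two area preserving Anosov diffeomorphisms of $\mathbb T^2$ whose entropies are logarithms of transcendental numbers. The suspension of their product action violates Corollary 3.

### 1.2. History and Context

Kalinin, Katok and Rodriguez Hertz [KKR] proved absolute continuity for maximal rank positive entropy systems. Katok and Rodriguez Hertz [KR1] extended this to the hypotheses of Corollary 2, in any rank $k\ge2$. They also obtained an algebraic model when the manifold is an infratorus and the action has suitable homotopy data. On general manifolds, arithmeticity was proved for $\mathbb Z^k$ in dimension $k+1$ in [KR2], and for $\mathbb R^k$ in dimension $2k+1$ in [U]. Both proofs use that the Lyapunov foliations are one dimensional and pairwise jointly integrable.

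The introduction of [KR2] suggests that arithmeticity should persist in the setting of [KR1]. Corollary 2 confirms this for $C^\infty$ actions. Theorem 1 also removes the restrictions on multiplicities and on positively proportional exponents. We know of no earlier arithmeticity theorem for non-uniformly hyperbolic abelian actions on general manifolds outside maximal rank.

### 1.3. Uniform v. Non-Uniform Hyperbolicity

For Anosov actions on general manifolds the known classification theorems give smooth conjugacies, under extra assumptions on the Lyapunov spaces. These assumptions include dimension one [KSp, SV], joint integrability, pinching or absence of resonances [DX], and invariant conformal structures [DSVX]. Our conclusion is measure theoretical, but it needs no Anosov element and none of these assumptions. In particular, Jordan blocks are allowed. The recent homogeneity theorems for higher rank lattices [RW, LM] rest on cocycle superrigidity, which is unavailable for abelian groups.

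Several of our tools come from earlier work:

- Transitive groups of symmetries of coarse Lyapunov leaves go back to Katok and Spatzier [KtS], where they arise as limits of isometries.
- The maps $g(x,y)$ of §5 are a version of the measurable connection of Eskin and Mirzakhani, as developed in [BEFR].
- Lemma 7 is a case of Ledrappier's invariance principle [L].
- Recovering a nilpotent group from a connection with parallel torsion is in the spirit of [BL].
- The circular ordering of exponents in §8 is borrowed from [SV].
- The measurable covering map and the homoclinic group follow [KR2, U].

The main new ingredient is a counting argument, Lemma 2, which replaces isometric behaviour by subexponential distortion.

## 2. Outline of the Argument

**Polynomial structures (§5).** Normal forms give an algebra of polynomial functions on each stable leaf, graded at almost every point. Comparing the gradings at two points gives holonomy maps between coarse Lyapunov leaves.

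**Smoothness of the Oseledets splitting (§6).** By TNS and a Hopf argument, almost all coarse leaves of a given type are isomorphic, together with their measurable Oseledets splittings. Recurrence then produces many symmetries of a single leaf. The counting lemma shows that the symmetry group has open orbits, so the splitting is smooth along leaves.

**Nilpotent structures (§7).** Each stable leaf becomes a nilpotent Lie group.

**Measurable covering map (§8).** On a frame bundle these groups generate one nilpotent group $N$, and $M$ becomes a quotient of $A\times N$ by a discrete group $\Gamma$.

**Homoclinic group (§9).** A second use of the counting lemma shows that $\Gamma\cap N$ is a lattice in $N$.

## 3. Preliminaries

### 3.1. Conventions

The non-ergodic elements of $A$ lie in countably many hyperplanes [PS1]. Fix a countable dense symmetric set $A_0$ of regular ergodic elements. From now on $b,b',c$ denote elements of $A_0$.

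Put $I_b=\{\chi\in\Sigma:\chi(b)<0\}$. The leaf $W^s_b(x)$ depends only on $I_b$, and grows with $I_b$. Since $\mu$ is absolutely continuous, the Jacobian of $\alpha$ is a measurable coboundary, so $\sum m_\chi\chi=0$. The classes of positively proportional exponents are denoted $\Sigma_j$, and we fix $\chi_j\in\Sigma_j$.

The symbol $M_0$ denotes an invariant conull Borel set, which we may shrink countably many times. Identities that hold almost everywhere for each $t\in A$ are made to hold on $M_0$ for all $t$ by the usual Fubini argument [Z, Appendix B].

Let $\Theta$ be a finite measurable function. For almost every $x$ and each $c$, the values $\Theta(\alpha_{nc}x)$ are bounded along a sequence of $n$ with gaps $o(n)$. We call these **good times**. The function $\Theta$ is always taken to dominate the measurable quantities in use, such as inverse radii of charts and norms of their derivatives.

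A leaf contracted by $\alpha_c$ is exhausted by the preimages of small balls at good times. Hence an invariant local property that holds near almost every point of a leaf holds on the whole leaf. We call this **spreading**.

An **$A$-bundle** is a smooth vector bundle over $M$ with a smooth linear lift of $\alpha$. The Oseledets theorem for $\mathbb R^k$ [BRW] splits it, and each of its measurable invariant subquotients, into weight spaces. A vector $v$ has **weight** $\omega\in A^*$ if $\|\alpha_tv\|=e^{\omega(t)+o(|t|)}$. Weights add in tensor products. By recurrence, measurable equivariant linear maps preserve weights, and measurable invariant subbundles are **graded**: they are the sums of their intersections with the weight spaces. The same holds for tensor bundles of $TM$ in class $C^{1+\theta}$. For functions we reverse the sign, so that a linear function on $E^\chi$ has weight $\chi$.

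### 3.2. Null Sets and the Hopf Argument

A family of leaves $W$ has property **(AC)** if a Borel set is $\mu$-null exactly when it is Lebesgue null in $W(x)$ for almost every $x$. Stable manifolds have this property, because their conditional measures are equivalent to leaf volume [LY, BP]. Given countably many such families, we may assume that $M_0$ is conull in $W(x)$ for every $x\in M_0$.

**Lemma 1.** *Let $\sim$ be an equivalence relation on $M_0$. Suppose that $x\sim y$ whenever $y$ lies on the orbit of $x$, in $W^s_b(x)$, or in $W^s_{-b}(x)$. Then one class is conull.*

*Proof.* Take a Pesin set $K$ and a point $x\in K\cap M_0$ in the support of $\mu|_K$. Saturate the local unstable manifold of $x$ by small orbit pieces. This gives a transversal to the local stable manifolds of the points of $K$ near $x$. Almost every point of the transversal lies in $M_0$ and is equivalent to $x$.

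The stable lamination is absolutely continuous [PS2], and so is $\mu$. Hence, for $\mu$-almost every $y\in K$ near $x$, the local stable manifold of $y$ meets the transversal at such a point. The class of $x$ is therefore invariant and contains a set of positive measure. ∎

### 3.3. Normal Forms

Let $f$ be a diffeomorphism of a compact manifold with an ergodic invariant measure. Let $W(x)$ be its stable manifolds, and let its negative exponents lie in $[-\lambda_{\max},-\lambda_{\min}]$. Give degree $\lambda$ to the linear functions on the Oseledets space of exponent $-\lambda$. A polynomial map $T_xW\to T_yW$ is **sub-resonant** if pulling back by it does not raise this weighted degree.

**Theorem 3** (Kalinin–Sadovskaya [KaS, Theorem 2.5, Corollaries 2.4 and 2.6]). *Let $f$ be $C^r$, where $r=\infty$ or $r=1+\theta>\lambda_{\max}/\lambda_{\min}$. There is a measurable family of $C^r$ diffeomorphisms $\mathcal H_x:W(x)\to T_xW$, with $\mathcal H_x(x)=0$ and $D_x\mathcal H_x=\mathrm{id}$, such that the following maps are sub-resonant polynomials for almost every $x$:*

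- *$\mathcal H_y\mathcal H_x^{-1}$, for $y\in W(x)$;*
- *$\mathcal H_{gx}\,g\,\mathcal H_x^{-1}$, for each measure preserving $C^r$ diffeomorphism $g$ commuting with $f$.*

*If $\lambda_{\max}<2\lambda_{\min}$, these maps are affine.*

## 4. A Criterion for Open Orbits

For an invertible matrix put $|g|=\max(\|g\|,\|g^{-1}\|)$. We write $S^\circ$ for the identity component of a Lie group $S$.

**Lemma 2.** *Let $G$ be a closed subgroup of $\mathrm{GL}_p(\mathbb R)$, let $X\subset\mathbb R^p$ be a $G$-invariant submanifold, and let $o\in X$ and $D\in G$. Assume that for some $C,\kappa>0$,*
$$|D^ngD^{-n}|\le C|g|,\qquad \|D^nz-o\|\le Ce^{-\kappa n}\|z-o\|\qquad(n\ge0,\ g\in G,\ z\in X).$$
*Let $S\le G$ be closed. Suppose that for almost every $z\in X$ there are $g,g_i\in G$ and $n_i\to\infty$ with*
$$go=z,\qquad \log|g_i|=o(n_i),\qquad gD^{n_i}g_i\in S.$$
*Then the orbit $S^\circ z$ is open for almost every $z\in X$.*

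*Proof.* Let $d=\dim X$. The points whose $S^\circ$-orbit is not open form a closed set, and we show that any compact subset $K$ of it is null. Fix a small $\varepsilon>0$. Let $K_n$ be the set of $z\in K$ for which there are $g,g'\in G$ with
$$go=z,\qquad |g|,|g'|\le e^{\varepsilon n},\qquad gD^ng'\in S.$$
Almost every point of $K$ lies in infinitely many $K_n$. So it suffices to prove that $\sum\operatorname{vol}K_n<\infty$. The constants $C_i$ below do not depend on $n$ or $\varepsilon$.

Fix $z_1\in K_n$, with associated $g_1,g_1'$. For any $z\in K_n$, the element
$$s=(gD^ng')(g_1D^ng_1')^{-1}=g\,D^n\big(g'g_1'^{-1}\big)D^{-n}\,g_1^{-1}$$
lies in $S$ and satisfies $|s|\le\varrho:=C_1e^{4\varepsilon n}$. Since $Do=o$, we have $sz_1=gD^ng'g_1'^{-1}o$. Hence
$$\|sz_1-z\|\le\delta:=C_1e^{(3\varepsilon-\kappa)n}.$$
Thus $K_n$ lies within $\delta$ of $\{sz_1:s\in S,\ |s|\le\varrho\}$.

Let $B$ be the unit ball of $\operatorname{Lie}S$. Choose a neighborhood $\Omega$ of the identity in $S$ such that
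$$\Omega\subset\exp(B\cap\mathfrak l^\perp)\exp(B\cap\mathfrak l)$$
for every subspace $\mathfrak l\subset\operatorname{Lie}S$. This is possible by the inverse function theorem and the compactness of Grassmannians. Take for $\mathfrak l$ the isotropy algebra of $z_1$. Then $\Omega z_1$ lies in a $C_2$-Lipschitz image of a unit ball of dimension at most $d-1$.

Since $S$ is closed, there is $\eta>0$ such that $\Omega$ contains every element of $S$ within $\eta$ of the identity. A maximal $\eta/\varrho$-separated subset $\{s_i\}$ of $\{s\in S:|s|\le\varrho\}$ has $O(\varrho^{C_3})$ elements, and the sets $s_i\Omega$ cover that set.

Therefore $K_n$ is covered by $O\big(\varrho^{C_3}(\varrho/\delta)^{d-1}\big)$ balls of radius $2\delta$. Each meets $K$ in volume $O(\delta^d)$. So $\operatorname{vol}K_n=O(e^{(C_4\varepsilon-\kappa)n})$, which is summable for small $\varepsilon$. ∎

## 5. Polynomial Structures for Leaves of Invariant Foliations

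In §§5–6 we assume the hypotheses of Theorem 1.

### 5.1. Graded Coordinates

**Proposition 1.** *Fix $b$ and an $A$-bundle $\mathcal E$. For $x\in M_0$ there is an algebra $R$ of smooth functions on the total space $\mathcal E|W^s_b(x)$, which depends only on the leaf. It has a grading*
$$R=\bigoplus_{w,d}R^{w,d}_x$$
*by weight $w\in A^*$ and by degree $d$ of homogeneity on the fibers. The pieces are finite dimensional, and depend measurably and equivariantly on $x$.*

*Moreover, $R$ is the polynomial algebra in a system of global coordinates that are homogeneous at $x$. These consist of:*

- ***base coordinates*** *($d=0$), which vanish at $x$, with $m_\chi$ of weight $\chi$ for each $\chi\in I_b$;*
- ***fiber coordinates*** *($d=1$), which restrict to a basis of $\mathcal E_x^*$.*

*Proof.* Compactify $\mathcal E$ to $\mathbb P(\mathcal E\oplus\mathbb R)$ and place $\mu$ on the zero section. The group $A\times\mathbb R$ acts, the last factor by scaling the fibers. For large $K$, the stable manifold of the element $(b,-K)$ through $x$ is $\widehat W=\mathcal E|W^s_b(x)$.

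Apply Theorem 3 to this element. Let $F_\lambda$ be the space of polynomials of weighted degree at most $\lambda$ in the chart $\mathcal H_x$, and put $R=\bigcup F_\lambda$. Each $F_\lambda$ depends only on the leaf and is equivariant under $A\times\mathbb R$.

For large $r$, taking the $r$-jet at $x$ embeds $F_\lambda$ in the jet space $J^r_x(\widehat W)$. This is a quotient of the $A$-bundle $\mathcal J$ of $r$-jets of functions on $\mathcal E$ along the zero section. So $F_\lambda$ splits into weight spaces for $A\times\mathbb R$. The scaling flow acts diagonalizably on jets, and its weight is the fiber degree $d$. Multiplication is equivariant, so we obtain a grading of the algebra $R$.

Filter $F_\lambda$ by the order of vanishing at $x$. The associated graded space is the part of $\operatorname{Sym}(T^*_x\widehat W)$ of weighted degree at most $\lambda$. Hence $R$ and $\operatorname{Sym}(T_x^*\widehat W)$ have the same finite weight multiplicities.

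Choose homogeneous elements of $R$ whose differentials at $x$ form a basis of $T^*_x\widehat W$. They vanish at $x$, because evaluation at $x$ is equivariant and their weights for $A\times\mathbb R$ are nonzero. Their monomials are linearly independent, so by the multiplicity count they span $R$. These functions and the components of $\mathcal H_x$ are polynomials in each other. So they are global coordinates. ∎

Call a nonempty set $I\subset\Sigma$ **convex** if it is an intersection of sets $I_c$. Then $I=\Sigma\cap\operatorname{cone}(I)$, and this cone is pointed.

Suppose that $\Sigma_j$ spans an extreme ray of $\operatorname{cone}(I)$. Then some $a\in A$ vanishes on $\Sigma_j$ and is negative on $I'=I\setminus\Sigma_j$. Perturbing $a$ shows that $I'$ is convex or empty. Each class $\Sigma_j\subset I_b$, and each convex subset of $I_b$, is obtained from $I_b$ by successively removing extreme classes.

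For convex $I$, let $W^I(x)$ be the set of endpoints of piecewise $C^1$ paths from $x$ whose length decays exponentially under $\alpha_{nc}$, for every $c$ with $I\subset I_c$. These sets form an invariant partition of $M$. We write $W^j$ for $W^{\Sigma_j}$.

**Lemma 3.** *If $I\subset I_b$ is convex and $x\in M_0$, then $W^I(x)$ is the subset of $W^s_b(x)$ on which the base coordinates with weights outside $I$ vanish.*

*Proof.* Call this coordinate subspace $L$, and let $I\subset I_c$. At good times, a coordinate of weight $\chi$ at $\alpha_{nc}x$ pulls back to a polynomial of weight $\chi$ at $x$, of size $e^{n\chi(c)+o(n)}$. If $\chi\notin I$, this polynomial vanishes on $L$, because $\chi\notin\operatorname{cone}(I)$. If $\chi\in I$, it is exponentially small. So paths in $L$ shrink exponentially at good times. They do so at all times, since the gaps are $o(n)$.

Conversely, a path as in the definition of $W^I(x)$ lies in $W^s_b(x)$. Let $y$ be its endpoint, and let $f$ be a base coordinate of weight $\chi\notin I$. Choose $c$ with $I\subset I_c$ and $\chi(c)>0$. The function $f\circ\alpha_{-nc}$ has size $e^{-n\chi(c)+o(n)}$ near $\alpha_{nc}x$ at good times. Evaluating it at $\alpha_{nc}y$ gives $f(y)=0$. ∎

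**Lemma 4.** *Let $I\subset I_b$ be convex, let $x,y\in M_0$ with $y\in W^I(x)$, and let $f\in R^{w,d}_x$. Then the nonzero components of $f$ at $y$ have fiber degree $d$ and weights in $w-\operatorname{cone}(I)$.*

*Proof.* Fiber degree does not depend on the base point. Let $I\subset I_c$. At good times, the jet of $f\circ\alpha_{-nc}$ at $\alpha_{nc}y$ is bounded by a constant times its jet at $\alpha_{nc}x$. So each weight $w'$ of $f$ at $y$ satisfies $w'(c)\ge w(c)$. Such $c$ are dense in the cone of elements that are nonpositive on $I$, and the claim follows by duality. ∎

**Lemma 5.** *The restriction of the graded algebra $R$ to $\mathcal E|W^I(x)$ is the same for all $b$ with $I\subset I_b$.*

*Proof.* Let $f$ have weight $w$ and fiber degree $0$ or $1$ in the algebra for $b'$. Polynomials for $b$ realize every $r$-jet along $W^I(x)$ at $x$, and taking jets preserves weights. So there is a polynomial $h$ for $b$, of the same weight and fiber degree, such that $f-h$ vanishes to order $r$ at $x$ along $W^I(x)$.

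At good times $(f-h)\circ\alpha_{-nb}$ has $C^{r+1}$ norm $e^{-nw(b)+o(n)}$ or less on a ball of fixed radius. For $y\in W^I(x)$ and $v\in\mathcal E_y$, Taylor's formula gives
$$|(f-h)(v)|=O\big(e^{Cn}e^{-(r+1)\kappa n}\big),$$
where $C$ and the contraction rate $\kappa>0$ do not depend on $r$. For large $r$ this forces $f=h$ on $\mathcal E|W^I(x)$. ∎

### 5.2. Holonomies

Let $x,y\in M_0$ lie on the same leaf of $W^s_b$. For $f\in R^{w,d}_x$, let $\vartheta_{xy}f$ be its component in $R^{w,d}_y$. By Lemma 4 and the pointedness of $\operatorname{cone}(I_b)$, the map $\vartheta_{xy}$ is multiplicative and $\vartheta_{yz}\vartheta_{xy}=\vartheta_{xz}$.

So $\vartheta_{xy}$ takes homogeneous coordinates at $x$ to homogeneous coordinates at $y$. It defines a polynomial vector bundle automorphism $g(x,y)$ of $\mathcal E|W^s_b(x)$ by
$$(\vartheta_{xy}f)\circ g(x,y)=f.$$
This map sends $x$ to $y$, each leaf $W^I(x)$ to $W^I(y)$, and the Oseledets splitting of $\mathcal E_x$ to that of $\mathcal E_y$. The family is equivariant, and $g(y,z)g(x,y)=g(x,z)$.

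**Lemma 6.** *Let $I\subset I_b$ be convex, let $\Sigma_j$ be an extreme class of $I$, and suppose that $I'=I\setminus\Sigma_j$ is nonempty. For $x\in M_0$, let $\pi_x$ be the map on $W^I(x)$ given by the base coordinates at $x$ with weights in $\Sigma_j$.*

1. *For $z\in W^I(x)\cap M_0$, the fiber of $\pi_x$ through $z$ is $W^{I'}(z)$, and $W^j(z)$ is a smooth global section of $\pi_x$.*
2. *Let $y\in W^{I'}(x)$, $z\in W^j(x)$ and $z'=g(x,y)z$ all lie in $M_0$. Then $z'\in W^{I'}(z)$ and $g(z,z')=g(x,y)$.*

*Proof.* Choose $a\in A$ vanishing on $\Sigma_j$ and negative on $I'$. Call $w(a)$ the $a$-degree of a polynomial of weight $w$.

(1) Base polynomials of positive $a$-degree at $z$ vanish on $W^I(z)$. Those of $a$-degree zero restrict to the polynomials in $\pi_z$. By Lemma 4, the span of the base polynomials of nonnegative $a$-degree is the same at $x$ and at $z$. So $\pi_x$ and $\pi_z$ differ by a polynomial automorphism of the target. The claims hold for $\pi_z$ by Lemma 3.

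(2) Let $f$ have $a$-degree $\lambda$ at $x$. Lemma 4 for $I'$ shows that $\vartheta_{xy}f$ is the component of $f$ of $a$-degree $\lambda$ at $y$, and that all other components have larger $a$-degree. Applied to the components of $\pi_x$, this shows that $g(x,y)$ preserves $\pi_x$. Hence $z'\in W^{I'}(z)$ by (1), and $\vartheta_{zz'}$ has the analogous description.

Lemma 4 for $\Sigma_j$ shows that the gradings by $a$-degree at $x$ and $z$ coincide. So do those at $y$ and $z'\in W^j(y)$. Therefore $\vartheta_{zz'}=\vartheta_{xy}$. ∎

By (1) and Fubini's theorem, (AC) passes from $W^I$ to $W^{I'}$. So it holds for every convex $I$.

## 6. Smoothness of the Oseledets Splitting along Invariant Foliations

A map on a leaf is **essentially smooth** if it agrees almost everywhere with a $C^\infty$ map.

**Proposition 2.** *The Oseledets splitting of any $A$-bundle $\mathcal E$ is essentially smooth on almost every leaf of each $W^j$.*

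*Proof.* By TNS there is $a\in\ker\chi_j$ at which no exponent outside $\Sigma_j$ vanishes. Choose $b$ near $a$ and $b'$ near $-a$, both negative on $\Sigma_j$. Then $\Sigma_j$ is an extreme class of both $I_b$ and $I_{b'}$, and
$$I_{-b}\subset I_{b'}.\tag{1}$$

*Step 1: a model.* Homogeneous coordinates, chosen measurably, give bundle isomorphisms
$$\tau_x:X\times U\to\mathcal E|W^j(x),$$
where $X$ and $U$ are fixed graded vector spaces. Let $G$ be the group of polynomial vector bundle automorphisms of $X\times U$ which, together with their inverses, pull polynomials of weight $w$ back to sums of polynomials with weights in $w-\mathbb R_{\ge0}\chi_j$.

By Lemma 4, $\tau_y^{-1}\tau_x\in G$ for $y\in W^j(x)\cap M_0$. The maps $\alpha_t$ and $g(x,y)$ preserve weights, so in these coordinates they also belong to $G$. By Lemma 5, this holds whether $g(x,y)$ is built from $b$ or from $b'$.

Pulling the Oseledets splitting back by $\tau_x$ gives a measurable map $\varphi_x$ from $X$ to the manifold of splittings of $U$, defined almost everywhere. The group $G$ acts on such maps, continuously for convergence in measure.

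*Step 2: almost all leaves are isomorphic.* Write $x\sim y$ if $\varphi_y\in G\varphi_x$. This relation holds along orbits and along the leaves of $W^j$.

Let $x_1,x_2\in M_0$ lie on one leaf of $W^s_b$, and put $I'=I_b\setminus\Sigma_j$. By Lemma 6(1), the fibers of $\pi_{x_1}$ define a diffeomorphism $W^j(x_1)\to W^j(x_2)$. So we can choose $x\in W^j(x_1)\cap M_0$ and $y\in W^j(x_2)\cap M_0$ with $y\in W^{I'}(x)$.

For almost every $z\in W^j(x)$, both $z$ and $z'=g(x,y)z$ lie in $M_0$. By Lemma 6(2), $g(x,y)=g(z,z')$ takes the splitting at $z$ to the splitting at $z'$. Thus $x\sim y$, and so $x_1\sim x_2$.

The same argument applies to $W^s_{b'}$, whose leaves contain those of $W^s_{-b}$ by (1). By Lemma 1 we may assume that all points of $M_0$ are equivalent.

*Step 3: counting symmetries.* Fix $x_0\in M_0$. Let $S\le G$ be the stabilizer of $\varphi_{x_0}$, a closed subgroup. Choose measurably $\iota_x\in G$ with $\iota_x\varphi_{x_0}=\varphi_x$. Let $D\in G$ multiply each coordinate of weight $w$ by $e^{w(b)}$.

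Let $F$ be the span of the polynomials of fiber degree at most one whose weights satisfy $w(b)\ge-\lambda$. Take $\lambda$ so large that $F$ contains the coordinates. Then $G$ embeds as a closed subgroup of $\mathrm{GL}(F^*)$, and evaluation on the zero section embeds $X$ equivariantly in $F^*$. Let $o$ be the image of the origin.

In a basis of monomials, conjugation by $D^n$ does not increase any matrix entry of an element of $G$. Also, $D$ contracts $X$ exponentially to $o$. So the two inequalities of Lemma 2 hold.

For $y\in W^j(x_0)\cap M_0$ put $y_n=\alpha_{-nb}y$. The element
$$\tau_{x_0}^{-1}\,\alpha_{nb}\,\tau_{y_n}\,\iota_{y_n}=(\tau_{x_0}^{-1}\tau_y)\,(\tau_y^{-1}\alpha_{nb}\tau_{y_n})\,\iota_{y_n}$$
lies in $S$. The first factor on the right sends $o$ to $\tau_{x_0}^{-1}(y)$. By the definition of weights, the second factor is $D^ns_n$ with $\log|s_n|=o(n)$ at good times. The third factor is bounded at good times.

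By Lemma 2, almost every point of $X$ has an open $S^\circ$-orbit. On such an orbit the $S^\circ$-invariant map $\varphi_{x_0}$ agrees almost everywhere with an equivariant map, and equivariant maps on an orbit are smooth. So the splitting is essentially smooth near almost every point of the leaf. Spreading completes the proof. ∎

**Proposition 3.** *Let $I\subset I_b$ be convex and let $\mathcal E$ be an $A$-bundle. For almost every $x$, the Oseledets splitting of $\mathcal E$ and the map $y\mapsto g(x,y)$ are essentially smooth on $W^I(x)$.*

*Proof.* First we show that the assertion about splittings, for all bundles, implies the assertion about $g$. The jet maps
$$F_\lambda\hookrightarrow J^r_y(\widehat W)\twoheadleftarrow\mathcal J_y$$
from Proposition 1 depend smoothly on $y$ along the leaf and preserve weights. If the splitting of $\mathcal J$ is essentially smooth, then so are the projections $p^w_y$ of $F_\lambda$ onto its weight spaces at $y$. Hence so are $\vartheta_{xy}=\sum_wp^w_yp^w_x$ and its inverse $\vartheta_{yx}$. After shrinking $M_0$, the smooth representatives take the original values at all points of $M_0$.

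Now we induct on the number of classes in $I$. Proposition 2 is the case of one class. Write $I=I'\cup\Sigma_j$ as in Lemma 6. By induction $g(x,y)$ extends smoothly to all $y\in W^{I'}(x)$, and the splitting of $\mathcal E$ is essentially smooth on $W^j(x)$. The map
$$W^{I'}(x)\times W^j(x)\to W^I(x),\qquad(y,z)\mapsto g(x,y)z$$
is a local diffeomorphism at $(x,x)$, since $g(x,y)x=y$ and $g(x,x)=\mathrm{id}$.

For almost every $(y,z)$ near $(x,x)$, Lemma 6(2) shows that the splitting at $g(x,y)z$ is the image under $g(x,y)$ of the splitting at $z$. So the splitting is essentially smooth near $x$ in $W^I(x)$, and we conclude by spreading. ∎

## 7. Nilpotent Structures for Stable Manifolds

The next proposition holds under the hypotheses of either theorem, with $r=\infty$ or $r=1+\theta$ respectively. Put $E^b=\bigoplus_{\chi\in I_b}E^\chi$.

**Proposition 4.** *There is a measurable invariant antisymmetric bilinear map $T_x:E_x\times E_x\to E_x$. For each $b$ there are also linear isomorphisms $P(x,y):E_x\to E_y$, defined for $x,y\in M_0$ on the same leaf of $W^s_b$. They have the following properties.*

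1. *The family $P$ is measurable and equivariant, preserves $T$ and the Oseledets splitting, and satisfies $P(y,z)P(x,y)=P(x,z)$.*
2. *$(E^b_x,T_x)$ is a nilpotent Lie algebra. There is a $C^r$ diffeomorphism $e^b_x$ from its simply connected group onto $W^s_b(x)$. It takes the identity to $x$, and the left invariant field of $v$ to the continuous extension of $y\mapsto P(x,y)v$.*
3. *If $\chi\in I_b\cap I_{b'}$ and $v\in E^\chi_x$, then $e^b_x(\exp v)=e^{b'}_x(\exp v)$. If this point $y$ lies in $M_0$, the two maps $P(x,y)$ agree.*

### 7.1. The Smooth Case

Take $\mathcal E=TM$, and let $P(x,y):T_xM\to T_yM$ be the restriction of $g(x,y)$ to the fiber. By Proposition 3 it extends smoothly in $y$ to the whole leaf.

**Lemma 7.** *Every measurable invariant tensor field $\sigma$ satisfies $P(x,y)\sigma(x)=\sigma(y)$ for almost every $x$ and almost every $y\in W^s_b(x)$.*

*Proof.* Let $f=\alpha_b$. By [LS] there is a measurable partition $\xi$ subordinate to $W^s_b$ such that the partitions $\xi_n=f^n\xi$ increase and their atoms shrink to points along the leaves. Let $\mu_x$ be the conditional measures of $\xi$. Put
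$$\Delta(x,y)=P(y,x)\sigma(y)-\sigma(x).$$
This tensor has weight zero, and $f_*\Delta(x,y)=\Delta(fx,fy)$.

Let $L_x$ be the smallest subspace containing $\Delta(x,y)$ for $\mu_x$-almost every $y$. Since $f(\xi(x))$ is a subset of $\xi(fx)$ of positive conditional measure, $f_*L_x\subset L_{fx}$. By recurrence $L$ is an $f$-invariant subbundle. Suppose that its rank $d$ is positive.

By martingale convergence and the leafwise continuity of $P$, for almost every $x$ the function $\Delta(x,\cdot)$ tends to $0$ in conditional measure on $\xi_n(x)$. By Egorov's theorem there are a set $K$ of positive measure and numbers $\delta_n\to0$ such that
$$\mu_x\{y:\|f^n_*\Delta(x,y)\|>\delta_n\}\le\delta_n\qquad\text{whenever }f^nx\in K.$$

For almost every $x$ we can find $\eta>0$ and $d$ sets of positive $\mu_x$-measure with the following property: for any points $y_1,\dots,y_d$, one from each set, the vectors $\Delta(x,y_i)$ span a parallelepiped of volume at least $\eta$ in $L_x$. It follows that
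$$|\det(f^n_*|L_x)|\le\delta_n^d/\eta$$
for all large $n$ with $f^nx\in K$.

So the Birkhoff sums of the logarithmic determinant, for the first return map to $K$, tend to $-\infty$ almost everywhere. An integrable function with this property has negative integral [Ke]. But this integral is zero, because all exponents on $L$ vanish. Hence $L=0$, and the lemma follows by spreading. ∎

*Proof of Proposition 4 under the hypotheses of Theorem 1.* For $v\in E^b_x$, the field $X_v(y)=P(x,y)v$ is smooth. It is tangent to $W^s_b(x)$ at almost every point, hence everywhere.

Let $I=I_b\cap I_{b'}$. On $W^I(x)$ the map $P$ is the same for $b$ and $b'$, by Lemma 5. Also $X_v$ is tangent to $W^I(x)$ whenever $v\in\bigoplus_{\chi\in I}E^\chi_x$.

By TNS, any two exponents $\chi,\chi'$ lie in a common $I_b$. So we may define
$$T_x(v,v')=[X_v,X_{v'}](x)\qquad(v\in E^\chi_x,\ v'\in E^{\chi'}_x),$$
and this does not depend on the choice of $b$. The tensor $T$ is invariant, so $T(E^\chi,E^{\chi'})\subset E^{\chi+\chi'}$, where the right side is zero if $\chi+\chi'\notin\Sigma$. Extend $T$ by zero on $O$ and apply Lemma 7. After shrinking $M_0$, this gives (1).

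Consequently $[X_v,X_{v'}]=X_{T_x(v,v')}$ on the whole leaf. So $(E^b_x,T_x)$ is a Lie algebra. It is nilpotent because its weights lie in an open half space.

The leaf is simply connected. Hence there is a unique local diffeomorphism from it to the corresponding group that sends $x$ to the identity and each $X_v$ to the left invariant field of $v$. These maps are equivariant. At good times they restrict to diffeomorphisms between neighborhoods of definite size. Since $\alpha_{nb}$ contracts both the leaf and the group, they are bijective. Their inverses $e^b_x$ satisfy (2), and (3) follows from the independence of $P$ noted above. ∎

### 7.2. The Case of General Position

*Proof of Proposition 4 under the hypotheses of Theorem 2.* The relation $\sum m_\chi\chi=0$ is the only linear relation among the exponents. So every proper nonempty $J\subset\Sigma$ equals $I_b$ for some $b$, and the negative numbers $\chi(b)$, $\chi\in J$, can be prescribed up to arbitrarily small errors. Write $W^J=W^s_b$.

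Taking these numbers nearly equal, Theorem 3 gives invariant $C^{1+\theta}$ affine structures on the leaves of $W^J$. Their parallel transport is bounded, with bounded inverse, at good times, so it preserves contraction rates. Each $E^\chi$ with $\chi\in J$ is the fastest subspace for some $c$ with $I_c=J$. Hence it is parallel. This defines $P$ on $E^\chi$ for $\chi\in J$.

For $\chi\notin J$, work on the larger leaves of $W=W^{\Sigma\setminus\{\chi\}}=W^s_c$, and identify $E^\chi$ with $TM/(O\oplus TW)$. This bundle is $\theta$-Hölder along local leaves. By Pesin theory, the Hölder constants grow at an arbitrarily small exponential rate along orbits. Let $i_n$ identify the fibers at $\alpha_{nc}x$ and $\alpha_{nc}y$ in a local trivialization, and put
$$P(x,y)=\lim_{n\to\infty}D\alpha_{-nc}\circ i_n\circ D\alpha_{nc}.$$
Since $E^\chi$ has a single exponent, conjugation by the cocycle up to time $n$ multiplies norms by at most $e^{o(n)}$. The points $\alpha_{nc}x$ and $\alpha_{nc}y$ converge exponentially. So the limit exists, is $\theta$-Hölder in $y$, and satisfies the composition rule.

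Two $\theta$-Hölder transports of $E^\chi$ along a stable leaf must agree if both are equivariant under an element contracting the leaf. Indeed, their ratio is exponentially close to the identity at good times, and pulling it back costs only $e^{o(n)}$.

This uniqueness shows that $P$ is equivariant under all of $A$. It also shows that along each $W^{\{\chi'\}}$ the transport does not depend on the set $J\ni\chi'$. The affine parametrization of $W^{\{\chi'\}}(x)$ is determined by the transport of $E^{\chi'}$, so it does not depend on $J$ either. Now (1)–(3) hold with $T=0$ and $e^b_x=\mathcal H_x^{-1}$. ∎

## 8. Frame Bundle and Measurable Covering Map

From here on, the proofs of the two theorems are the same.

Let $V_\chi=\mathbb R^{m_\chi}$ and $V=\bigoplus V_\chi$. A **frame** at $x$ is a graded isomorphism $q:V\to E_x$. Pulling $T_x$ back by all frames gives an orbit of $\prod\mathrm{GL}(V_\chi)$ in $\Lambda^2V^*\otimes V$. Orbits of algebraic actions are locally closed, so by ergodicity this orbit is constant on $M_0$ [Z, Chapters 2–3].

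Fix a bracket $[\cdot,\cdot]$ in this orbit. Let $H$ be its group of graded automorphisms, and let $Q\to M_0$ be the principal $H$-bundle of frames taking $[\cdot,\cdot]$ to $T$. The real algebraic group $H$ contains the central elements $D_t$, $t\in A$, which act on $V_\chi$ by $e^{\chi(t)}$.

Give $Q$ the measure class of $\mu$ times Haar measure. Let $\mathcal A$ be the Polish group of its nonsingular automorphisms, acting on the right. The groups $A$ and $H$ act on $Q$ and commute.

Let $N_b$ be the simply connected group with Lie algebra $\bigoplus_{\chi\in I_b}V_\chi$. For $q\in Q_x$ and $n\in N_b$ put
$$q\cdot n=P(x,y)\circ q,\qquad y=e^b_x(q(n)),$$
whenever $y\in M_0$. By Proposition 4, this partially defined operation obeys the law of a free right action.

By (AC) and Fubini's theorem, a Borel set $B\subset Q$ is null exactly when $\{n:q\cdot n\in B\}$ is Haar null for almost every $q$. Hence each map $q\mapsto q\cdot n$ is defined almost everywhere and is nonsingular. We obtain a measurable, and therefore continuous, injective homomorphism $u:N_b\to\mathcal A$.

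It commutes with $A$, and $(qh)\cdot n=(q\cdot h(n))h$ for $h\in H$. By Proposition 4(3), $u(\exp v)$ does not depend on $b$ for $v\in V_\chi$.

**Proposition 5.** *$(V,[\cdot,\cdot])$ is a nilpotent Lie algebra. If $N$ is its simply connected group, the actions above extend to a continuous homomorphism*
$$G:=A\times(N\rtimes H)\to\mathcal A.$$

*Proof.* Choose a plane $\Pi\subset A$ on which non-proportional exponents remain linearly independent. Label the classes $\Sigma_1,\dots,\Sigma_p$ in the circular order of their rays in $\Pi^*$. Start the labeling so that $I_b=\Sigma_1\cup\dots\cup\Sigma_l$ for some $b$ and $l$.

An **interval** is a set of consecutive classes lying in an open half plane. An interval $J$ is contained in some $I_c$, and it spans a subalgebra with group $N_J\le N_c$. The restriction of $u$ to $N_J$ does not depend on $c$. Removing an end class from $J$ gives a normal subgroup of $N_J$. By induction, multiplication in circular order is a diffeomorphism $\prod_{j\in J}N_j\to N_J$.

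Let $\mathcal X=N_1\times\dots\times N_p$. With indices modulo $p$, define
$$\Phi_i:\mathcal X\to\mathcal A,\qquad\Phi_i(n)=u(n_i)u(n_{i+1})\cdots u(n_{i-1}).$$
By TNS, the line through $\chi_i$ divides the other classes into two intervals $J^+$ and $J^-$, and each remains an interval when $i$ is added. For $n^\pm\in N_{J^\pm}$ we therefore have
$$u(n_i)\,u(n^+)\,u(n^-)=u(n_in^+n_i^{-1})\,u(n_in^-n_i^{-1})\,u(n_i).$$
So $\Phi_i=\Phi_{i+1}\circ\rho_i$ for a diffeomorphism $\rho_i$ of $\mathcal X$. All the $\Phi_i$ thus have the same image. This image is invariant under left multiplication by every $u(N_i)$, so it is the group that they generate.

We claim that $\Phi_1$ is injective. It suffices to show that the closed subgroup
$$K=\{(n,n')\in N_b\times N_{-b}:u(n)=u(n')\}$$
is trivial. It is invariant under all $D_t$. If it is nontrivial, it contains a nonconstant $D_t$-orbit, so its Lie algebra is nonzero and graded. The two factors have disjoint sets of weights. So $K$ meets one of them nontrivially, which contradicts the injectivity of $u$ on that factor.

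Thus each $\Phi_i$ is a bijection from $\mathcal X$ onto a subgroup $N\le\mathcal A$, and these charts are smoothly compatible. Left multiplication $N_i\times N\to N$ is smooth in the chart $\Phi_i$. Multiplication and inversion in $N$ are compositions of such maps, so $N$ is a simply connected Lie group.

Each $N_J$ is a Lie subgroup of $N$, and any two classes lie in a common interval. So $\operatorname{Lie}N=(V,[\cdot,\cdot])$. The derivation acting on $V_\chi$ by $\chi(b)$ is invertible, so $V$ is nilpotent by Jacobson's theorem [J]. The relations with $A$ and $H$, and the agreement with $u$ on every $N_c$, hold because they hold on the generators $\exp V_\chi$. ∎

By Mackey's point realization theorem [Ma], this homomorphism comes from a Borel action of $G$ on a space isomorphic to $Q$ modulo null sets. Apply the Fubini argument of §3.1 to the finitely many groups $A\times(N_b\rtimes H)$. After shrinking $M_0$, we may assume that the Borel action extends the given action of $A\times H$ on $Q$, and that it sends $q$ to $q\cdot n$ whenever the latter is defined.

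Declare $x\sim y$ if $Q_x$ and $Q_y$ lie in one $G$-orbit. By Lemma 1, one orbit is conull. Therefore
$$Q=\Gamma\backslash G\quad\text{modulo null sets},$$
with the Haar measure class, for a closed subgroup $\Gamma\le G$.

Write $\mathfrak g=(A\oplus\mathfrak h)\oplus\bigoplus V_\chi$, and give the first summand weight zero.

**Lemma 8.** *If a subspace $\mathfrak k\subset\mathfrak g$ is $\operatorname{Ad}\Gamma$-invariant, then $\operatorname{Ad}(g^{-1})\mathfrak k$ is graded for every $g\in G$.*

*Proof.* The map $\Gamma g\mapsto\operatorname{Ad}(g^{-1})\mathfrak k$ is $A$-invariant and $H$-equivariant. So it defines a measurable invariant subbundle of $Q\times_H\mathfrak g$. The latter bundle is the sum of $E$, a trivial bundle, and a subbundle of $\bigoplus\operatorname{End}(E^\chi)$. Its weight spaces thus correspond to the summands of $\mathfrak g$. The claim follows for almost every $g$, and for all $g$ by continuity. ∎

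Apply this to $\mathfrak k=\operatorname{Lie}\Gamma$. The isotropy algebra of each point of $Q$ is graded. It meets no $V_\chi$, because the groups $N_b$ act freely. It does not meet $A\oplus\mathfrak h$, because $\alpha$ is locally free and $H$ acts freely. Hence $\Gamma$ is discrete.

Dividing by $H$ gives the **measurable covering map**
$$\Psi:A\times N=G/H\to\Gamma\backslash G/H=M.$$
It intertwines translation in $A$ with $\alpha$, and the Haar class with the class of $\mu$. By Proposition 4(2), it has the leafwise regularity stated in the theorems.

An element $\gamma=(t,n,h)\in\Gamma$ acts on $A\times N$ by $(s,m)\mapsto(s+t,\,n\,h(m))$. Since $H$ acts freely on $Q$, this action is free almost everywhere. Its orbits are the fibers of the countable-to-one Borel map $\Psi$, so it has a Borel fundamental domain.

## 9. Homoclinic Group and Conclusion of the Proofs

Following [KR2, U], we call $\Gamma$ the **homoclinic group**. We regard $G$ as a real algebraic group in which $A$ is unipotent. We measure $|g|$ in a faithful algebraic representation.

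**Lemma 9.** *Fix $b$. For almost every $g\in G$ there are $n_i\to\infty$ and $g_i\in G$ such that $\log|g_i|=o(n_i)$ and $gD_b^{n_i}g_i\in\Gamma$.*

*Proof.* Choose a measurable map $\hat g:M_0\to G$ with $\Gamma\hat g(x)\in Q_x$. Let the frame $\Gamma g$ lie over $x$, and put $x_n=\alpha_{-nb}x$. Then
$$\Gamma g\,(-nb)=\Gamma\hat g(x_n)h_n,$$
where $h_n\in H$ is the matrix of $D\alpha_{-nb}$ in the two frames. By the Oseledets theorem, $h_n=s_nD_b^{-n}$ with $\log|s_n|=o(n)$ at good times. So $gD_b^n\,(-nb)\,s_n^{-1}\hat g(x_n)^{-1}\in\Gamma$. The element $-nb\in A$ has polynomial size, and $\hat g(x_n)$ is bounded at good times. ∎

Let $B$ be the closure of the projection of $\Gamma$ to $A\times H$. We use Auslander's theorem [R, Theorem 8.24]: if a discrete subgroup of a Lie group is projected modulo a closed connected solvable normal subgroup, then the closure of the image has solvable identity component. So $B^\circ$ is solvable, and
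$$\Gamma_1=\Gamma\cap(N\rtimes B^\circ)$$
is a solvable normal subgroup of $\Gamma$.

**Lemma 10.** *The Zariski closure of $\Gamma_1$ contains $N$.*

*Proof.* Write $V/[V,V]=\bigoplus\bar V_\chi$. Fix $\chi$ with $\bar V_\chi\ne0$, and choose $b$ with $\chi(b)<0$. The group $G_\chi=A\times(\bar V_\chi\rtimes H)$ is a quotient of $G$, and it acts affinely on $\bar V_\chi$. Let $S$ be the closure of the image of $\Gamma$ in $G_\chi$.

Represent $G_\chi$ on $(\bar V_\chi\oplus\mathbb R)\oplus V\oplus(A\oplus\mathbb R)$, by its affine action on $\bar V_\chi$, the linear action of $H$ on $V$, and translations of $A$. Conjugation by $D_b$ contracts $\bar V_\chi$ and fixes $A\times H$. So Lemma 2 applies with $X=\bar V_\chi\times\{1\}$ and $D=D_b$, its last hypothesis being Lemma 9. Hence $S^\circ$ has an open orbit, say through $go$.

The preimage of $\operatorname{Lie}S$ in $\mathfrak g$ is $\operatorname{Ad}\Gamma$-invariant. By Lemma 8, $\operatorname{Ad}(g^{-1})\operatorname{Lie}S$ is graded. Its weight zero part vanishes at $o$, and its orbit through $o$ is open, so it contains $\bar V_\chi$. Since $\bar V_\chi$ is an ideal, $\bar V_\chi\subset\operatorname{Lie}S$.

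The elements of $\Gamma$ that map into $S^\circ$ belong to $\Gamma_1$, and their images are dense in $S^\circ$. Let $\mathfrak z$ be the Lie algebra of the Zariski closure of $\Gamma_1$. Then the image of $\mathfrak z$ in $\operatorname{Lie}G_\chi$ contains $\bar V_\chi$. By Lemma 8, $\mathfrak z$ is graded, so $\mathfrak z\cap V_\chi$ maps onto $\bar V_\chi$.

This holds for every $\chi$, so the subalgebra $\mathfrak z\cap V$ maps onto $V/[V,V]$. Since $V$ is nilpotent, $V\subset\mathfrak z$. ∎

**Proposition 6.** *$\Lambda=\Gamma\cap N$ is a cocompact lattice in $N$.*

*Proof.* Take $\gamma=gD_b^{n}g_i\in\Gamma$ from Lemma 9, with $n=n_i$ large. The eigenvalues of its $H$-component on $V_\chi$ have modulus $e^{n\chi(b)+o(n)}\ne1$. The map $\operatorname{Ad}\gamma|_V$ has the same eigenvalues, because inner automorphisms of $N$ act trivially on the quotients of the lower central series.

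The group $\langle\Gamma_1,\gamma\rangle$ is solvable. Choose a finite index subgroup $\Gamma_2$ of it whose Zariski closure $L$ is Zariski connected. Then $L$ contains $N$, by Lemma 10, and a positive power $\gamma^p$.

The commutator group $U$ of $L$ is unipotent and lies in $N\rtimes H$. Its Lie algebra contains $(\operatorname{Ad}\gamma^p-1)V=V$. Hence $U=N\rtimes U_0$, where $U_0=U\cap H$. The discrete group $\Delta=\Gamma\cap U$ contains $[\Gamma_2,\Gamma_2]$, so it is Zariski dense in $U$. Therefore it is a cocompact lattice in $U$ [R, Chapter II].

It remains to show that $U_0$ is trivial. A slice $\{s\}\times N$ of the fundamental domain of $\Gamma$ provides a set $F\subset N=U/U_0$ of positive measure such that $\delta F\cap F=\emptyset$ for all $\delta\in\Delta\setminus\{1\}$. Let $\Omega$ be a compact neighborhood of the identity in $U_0$, and suppose that $1\ne v\in U_0$.

Apply Poincaré recurrence to right translation by $v$ on $\Delta\backslash U$. There are arbitrarily large $m$ and elements $\delta\in\Delta$ such that $\delta F\Omega$ meets $F\Omega v^m$. Projecting to $U/U_0$ gives $\delta=1$, and then $v^m\in\Omega^{-1}\Omega$. This is impossible, since the powers of a nontrivial unipotent element leave every compact set. ∎

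*Proof of Theorems 1 and 2.* The group $\Gamma$ normalizes the lattice $\Lambda$, so it preserves Haar measure on $A\times N$. The quotient $\Gamma/\Lambda$ acts on $A\times(\Lambda\backslash N)$. Some bounded set of positive measure has pairwise disjoint translates under this action.

The translates by elements with bounded $A$-component stay in a fixed compact set, so there are only finitely many such elements of $\Gamma/\Lambda$. Hence the projection $\Gamma\to A$ has discrete image $Z$, and its kernel $\Gamma_0$ contains $\Lambda$ with finite index. The measure $\mu$ projects to a translation invariant probability measure on $A/Z$, so $Z$ is a lattice.

Put $Y=\Gamma_0\backslash N$. For $z\in Z$, let $\gamma_z$ be the affine map of $Y$ induced by the inverse of any element of $\Gamma$ over $z$. Then $\Gamma\backslash(A\times N)$ is the suspension of this action.

Under $\Psi$, its normalized Haar measure corresponds to an invariant probability measure equivalent to $\mu$. By ergodicity the two are equal. The grading and the leafwise regularity were obtained in §8. In Theorem 2 we have $T=0$, so $N$ is abelian. ∎

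*Proof of Corollary 1.* Apply the theorems to the suspension. Its projection to $A/\mathbb Z^k$ is constant on stable manifolds, so its lift to $Q$ is invariant under $N\rtimes H$. On $A\times N$ it therefore has the form $(s,m)\mapsto s+\text{const}$. Invariance under $\Gamma$ gives $Z\subset\mathbb Z^k$. Now restrict the isomorphism to almost any fiber over $A/\mathbb Z^k$. ∎

*Proof of Corollary 2.* Under these hypotheses $\mu$ is absolutely continuous, by [KR1, §2.1]. So Theorem 1 applies. ∎

*Proof of Corollary 3.* Let $q(s,m)=\Gamma(s,m,1)$, a frame at $\Psi(s,m)$. Then $D\alpha_t\circ q(s,m)=q(s+t,m)$. For $\gamma=(z,n,h)\in\Gamma$ we have $q(s,m)=q(\gamma(s,m))\,h$.

The linear parts of $\Gamma_0$ form a finite group. So, by recurrence, the eigenvalues of $h^{-1}$ on $V_\chi$ have modulus $e^{\chi(z)}$. They are eigenvalues of $\operatorname{Ad}\gamma^{-1}$, which preserves the additive lattice spanned by $\log\Lambda$. Hence they and their moduli are algebraic units.

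Finally, assign volume $e^{m_\chi\chi(s)}$ to the basis of $E^\chi$ given by $q(s,m)$. This is $\Gamma$-invariant, so it defines a measurable density on $E^\chi$. The map $D\alpha_t$ multiplies that density by $e^{m_\chi\chi(t)}$. ∎

**Remark 3.** In Theorem 2, suppose that all $m_\chi=1$, so that $H$ is diagonal. A proper nonzero sum of lines $V_\chi$ cannot be rational with respect to $\Lambda$. Otherwise $\Gamma$ would act on it with determinant $\pm1$, and the corresponding exponents would sum to zero, contrary to general position.

The eigenspaces for $\pm1$ of the linear part of an element of $\Gamma$ are rational sums of such lines. So a linear part with an eigenvalue $\pm1$ equals $\pm I$. Thus $Y$ is a torus or its quotient by $\pm I$, and $\gamma_z$ is hyperbolic for $z\ne0$. This is the affine Cartan model of [KR2, U].

## References

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

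[BL] Y. Benoist, F. Labourie, Sur les difféomorphismes d'Anosov affines à feuilletages stable et instable différentiables, *Invent. Math.* 111 (1993).

[BEFR] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, arXiv:2502.14042.

[BRW] A. Brown, F. Rodriguez Hertz, Z. Wang, Smooth ergodic theory of $\mathbb Z^d$-actions, *J. Mod. Dyn.* 19 (2023).

[DSVX] D. Damjanović, R. Spatzier, K. Vinhage, D. Xu, Anosov actions: classification and the Zimmer program, arXiv:2211.08195.

[DX] D. Damjanović, D. Xu, On classification of higher rank Anosov actions on compact manifold, *Israel J. Math.* 238 (2020).

[J] N. Jacobson, A note on automorphisms and derivations of Lie algebras, *Proc. Amer. Math. Soc.* 6 (1955).

[KKR] B. Kalinin, A. Katok, F. Rodriguez Hertz, Nonuniform measure rigidity, *Ann. of Math.* 174 (2011).

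[KaS] B. Kalinin, V. Sadovskaya, Normal forms for non-uniform contractions, *J. Mod. Dyn.* 11 (2017); arXiv:1604.03963.

[KSp] B. Kalinin, R. Spatzier, On the classification of Cartan actions, *Geom. Funct. Anal.* 17 (2007).

[KR1] A. Katok, F. Rodriguez Hertz, Measure and cocycle rigidity for certain non-uniformly hyperbolic actions of higher rank abelian groups, *J. Mod. Dyn.* 4 (2010); arXiv:1001.2473.

[KR2] A. Katok, F. Rodriguez Hertz, Arithmeticity and topology of smooth actions of higher rank abelian groups, *J. Mod. Dyn.* 10 (2016); arXiv:1305.7262.

[KtS] A. Katok, R. Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions, *Proc. Steklov Inst. Math.* 216 (1997).

[Ke] H. Kesten, Sums of stationary sequences cannot grow slower than linearly, *Proc. Amer. Math. Soc.* 49 (1975).

[L] F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in Lecture Notes in Math. 1186, Springer, 1986.

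[LS] F. Ledrappier, J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, *Ergodic Theory Dynam. Systems* 2 (1982).

[LY] F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, *Ann. of Math.* 122 (1985).

[LM] H. Lee, A. Maldonado, On the classification of volume-preserving Anosov actions by higher-rank lattices, arXiv:2611.36597.

[Ma] G. Mackey, Point realizations of transformation groups, *Illinois J. Math.* 6 (1962).

[PS1] C. Pugh, M. Shub, Ergodic elements of ergodic actions, *Compositio Math.* 23 (1971).

[PS2] C. Pugh, M. Shub, Ergodic attractors, *Trans. Amer. Math. Soc.* 312 (1989).

[R] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[RW] F. Rodriguez Hertz, Z. Wang, Real-analytic actions of higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.

[SV] R. Spatzier, K. Vinhage, Cartan actions of higher rank abelian groups and their classification, *J. Amer. Math. Soc.* 37 (2024).

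[U] A. Uzman, Arithmeticity for smooth maximal rank positive entropy actions of $\mathbb R^k$, arXiv:2307.09433.

[Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
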